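\documentclass[11pt]{amsart}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[pdfborder={0 0 0}]{hyperref}

\newcommand\E{\mathbb E}
\newcommand\PP{\mathbb P}
\newcommand\N{\mathbb N}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\cB{\mathcal B}
\newcommand\cF{\mathcal F}
\newcommand\cG{\mathcal G}
\newcommand\cM{\mathcal M}
\newcommand\cP{\mathcal P}
\newcommand\eps{\varepsilon}
\newcommand{\ps}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{assump}{Assumption}
\renewcommand{\theassump}{(A\arabic{assump})}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\title[Gaussian fluctuations through shocks]{Gaussian fluctuations through shocks for asymmetric zero-range processes in every dimension}
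\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a non-equilibrium central limit theorem in the Euler scaling for asymmetric zero-range processes with bounded concave rates. It holds in every dimension and at all times, including after shocks have formed. The fluctuation field is the initial one pushed forward by the generalised characteristics of the limiting conservation law. The earlier theorems of this type, by Ferrari and Fontes, Rezakhanlou and Sepp\"al\"ainen, are one-dimensional. We also prove that second class particles follow the characteristics in every dimension, and we obtain a variance bound of optimal order which does not require concavity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A central open problem in the theory of hydrodynamic limits is to prove, away from equilibrium, the central limit theorem that goes with the law of large numbers; see \cite{Spohn} and \cite[Chapter 11]{KL}. For driven systems, observed on space and time scales of the same order $N$, the density obeys a hyperbolic conservation law. Rezakhanlou \cite{Rez91} proved this in 1991 for attractive systems on $\Z^d$, for every $d$ and for all times. The expected picture at the next order $N^{-d/2}$ is simple: the randomness of the dynamics is invisible, and the initial fluctuations are transported by the linearised conservation law.

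\medskip

We establish this picture for zero-range processes, in which particles leave a site $x$ at a rate $g(\eta_x)$ that depends on its occupation number $\eta_x$. The difficulty is that the equation for the fluctuations of $\eta_x$ involves those of $g(\eta_x)$. To close it, one would replace the second field by a multiple of the first, with an error $o(N^{-d/2})$. But the law of the system at time $t$ is not explicit, and local equilibrium does not describe it at this precision, even before the first shock (Example~\ref{ex:smooth}). After the first shock, the coefficient of the linearised equation is discontinuous precisely on the set where the fluctuations accumulate (Example~\ref{ex:shock}).

We avoid this replacement by means of an idea from kinetic theory. We regard the particle system and the limit equation as semigroups acting on functions of the initial state, and we differentiate both with respect to that state.

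\subsection{Known results}
In equilibrium, the Euler-scale fluctuation field is translated at the characteristic velocity; see for instance \cite{Gon}. Out of equilibrium, the results for nonlinear fluxes concern dimension one. G\"artner and Presutti \cite{GP} and Ferrari and Fontes \cite{FF} study nearest-neighbour exclusion with two constant initial densities. General profiles are treated by Rezakhanlou \cite{Rez02} for totally asymmetric exclusion and by Sepp\"al\"ainen \cite{Sep02} for Hammersley's process. Both use an exact microscopic variational formula for the height function. That second class particles follow characteristics is also known in dimension one \cite{Rez95,Sep01}.

In the diffusive scaling, the limit equation is parabolic and the noise of the dynamics survives in the limit. There, non-equilibrium fluctuations were obtained by Chang and Yau \cite{CY} for $d=1$, and by Jara and Menezes \cite{JM} and Landim and Sethuraman \cite{LS} for exclusion models with $d\le3$. The last two works use relative entropy and need a smooth macroscopic solution. Marahrens, Menegaki and Mouhot \cite{MMM} developed a consistency-stability approach to the diffusive hydrodynamic limit of zero-range processes, and they leave solutions with shocks as a goal for future work.

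To our knowledge, no non-equilibrium central limit theorem was known for a driven lattice gas with nonlinear flux in the Euler scaling in dimension $d\ge2$, even for short times. Our theorem also seems to be new for $d=1$ when the rates or the jump law are general, since the variational formula is then unavailable.

\subsection{Main results}
Let $d\ge1$. Let $p$ be a probability on $\Z^d\setminus\{0\}$ whose support lies in $\{|z|\le R\}$ and generates the group $\Z^d$. Let $g:\N=\{0,1,\dots\}\to\R_+$. Throughout the paper we assume that
\[
\gamma:=\sum_z z\,p(z)\ne0,\qquad g\text{ is bounded and nondecreasing},\qquad g(0)=0<g(1).
\]
We set $a(k):=g(k+1)-g(k)$, and we call $g$ \emph{concave} if $a$ is nonincreasing. The standard examples $g(k)=\mathbf 1_{k\ge1}$ and $g(k)=1-q^k$, $0<q<1$, are concave.

In the process $\eta(t)\in\N^{\Z^d}$, a particle moves from $x$ to $x+z$ at rate $Np(z)g(\eta_x)$. There is an invariant product measure of each density $r\ge0$. We write $\nu_r$ for its one-site marginal, $\chi(r)$ for the variance of $\nu_r$, and $\Phi(r)$ for the mean of $g$ under $\nu_r$. The hydrodynamic equation is
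\begin{equation}\label{eq:CL}
\partial_t\rho+\gamma\cdot\nabla\Phi(\rho)=0 .
\end{equation}
For concave $g$, we denote by $X_t(y)$ the position at time $t$ of the generalised characteristic of \eqref{eq:CL} issued from $y$ (Definition~\ref{def:flow}). It moves with velocity $\Phi'(\rho_0(y))\gamma$ until it meets a shock, and it stays in the shock afterwards.

\subsubsection*{Initial data}
A \emph{profile} is a bounded Borel function $\rho:\R^d\to\R_+$ that is continuous at almost every point. The process \emph{starts from $\rho$} if the variables $\eta_x(0)$ are independent with laws $\nu_{\rho(x/N)}$. We fix a profile $\rho_0$. For the process started from $\rho_0$, the fluctuation field is
\[
Y^N_t(\varphi):=N^{-d/2}\sum_{x\in\Z^d}\varphi(x/N)\big(\eta_x(t)-\E\eta_x(t)\big).
\]

Our results can be summarised as follows.

\begin{thm}\label{thm:intro}
Let $d\ge1$ and $\varphi\in C_c^\infty(\R^d)$.
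\begin{enumerate}[(1)]
\item (Theorem~\ref{thm:var}) There is a constant $C$ such that $\E|Y^N_t(\varphi)|^2\le C(1+t)$ for all $N\ge1$ and $t\ge0$.

\item (Theorem~\ref{thm:second}) If $g$ is concave and $t>0$, then for almost every $y$ a second class particle started at $\lfloor Ny\rfloor$ is at $NX_t(y)+o(N)$ at time $t$, in probability. If $\rho_0$ is continuous, this holds for every $y$.

\item (Theorem~\ref{thm:clt}) If $g$ is concave, then for every $t\ge0$
\[
\lim_{N\to\infty}\E\big|Y^N_t(\varphi)-Y^N_0(\varphi\circ X_t)\big|^2=0 .
\]
The finite-dimensional laws of $Y^N$ converge to those of the centred Gaussian field with covariance
\begin{equation}\label{eq:cov}
\E\big[Y_t(\varphi)Y_s(\psi)\big]=\int_{\R^d}\varphi(X_t(y))\,\psi(X_s(y))\,\chi(\rho_0(y))\,dy .
\end{equation}
\end{enumerate}
\end{thm}

\begin{rem}
The field is centred at its expectation. For $d\ge2$ this is the natural choice, because the mean density is expected to carry a viscous correction of order at least $1/N$. For $d=1$ the results of \cite{Rez02,Sep02} also allow centring at the solution of the limit equation, which we do not prove here. We make no claim about tightness in the Skorokhod topology.
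\end{rem}

\subsection{Strategy}
We take the semigroup viewpoint from the consistency-stability method of Mischler, Mouhot and Wennberg \cite{MM,MMW}, in the second-order form that Carrapatoso \cite{Car} introduced for the Landau equation. In that work the particle semigroup is compared with the pullback of the limit flow, and the error is controlled by the second differential of the flow with respect to the initial datum. No such bound is available when shocks are present. Our argument also has a second-order condition, but we put it on the particle semigroup, and we ask for a \emph{sign} instead of a bound. This is enough to turn the convergence of the semigroups into the convergence of their first differentials, which accounts for the initial randomness.

It remains to show that the noise of the dynamics is negligible. We bound its variance by a Dirichlet form of the first differential. The main observation is that the differential preserves subharmonicity for the random walk with steps $p$. Its Dirichlet form is thus the quadratic variation of a submartingale, and we control this by the oscillation of the submartingale along a short piece of path.

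Several ingredients have one-dimensional precedents. Ferrari and Kipnis \cite{FK} find the law of a second class particle by differentiating a hydrodynamic limit. Concavity of the rates is used to order second class particles in \cite{Rez95,BKS}. In equilibrium, these particles are related to variances in \cite{BS1}.

\subsection{Organisation of the paper}
Section~\ref{sec:model} describes the particle system, the limit equation and the second class particle. Section~\ref{sec:abs} contains the abstract result (Theorem~\ref{thm:abs}). In Section~\ref{sec:app} we check its assumptions and prove Theorems~\ref{thm:var} and~\ref{thm:second}. The central limit theorem is proved in Section~\ref{sec:clt}.

\section{The zero-range model}\label{sec:model}

\subsection{Master equation}\label{ssec:master}
Let $\delta_x$ be the configuration with a single particle at $x$. The law of the process solves $\frac{d}{dt}\E F(\eta(t))=\E L^NF(\eta(t))$, where
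\[
L^NF(\eta)=N\sum_{x,z}p(z)\,g(\eta_x)\big[F(\eta-\delta_x+\delta_{x+z})-F(\eta)\big].
\]
We use the graphical construction. Each pair $(x,z)$ carries a Poisson process of points $(t,v)\in\R_+\times(0,\|g\|_\infty]$ with intensity $Np(z)\,dt\,dv$. At such a point, a particle jumps from $x$ to $x+z$ if $v\le g(\eta_x)$. Since $g$ is nondecreasing, this construction preserves the coordinatewise order of configurations.

We recall some standard facts \cite{Andjel,KL}. With $g(k)!=g(1)\cdots g(k)$, the weight $\nu_r(k)$ is proportional to $\Phi(r)^k/g(k)!$. The function $\Phi$ is a smooth bijection from $[0,\infty)$ onto $[0,\|g\|_\infty)$, with $\Phi'>0$ and $\Phi'(0)=g(1)$. The laws $\nu_r$ have exponential tails and increase stochastically with $r$. We set
\[
\bar\rho:=\sup\rho_0+2,
\]
and from now on all profiles take values in $[0,\bar\rho]$. By comparison with the stationary process of density $\bar\rho$, each moment of $\eta_x(t)$ is bounded uniformly in $x$, $t$ and $N$.

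The next fact is known \cite{BS2}; we include a short proof.

\begin{lemma}
If $g$ is concave, then $\Phi''<0$ on $(0,\infty)$.
\end{lemma}

\begin{proof}
We have $\partial_r\nu_r(k)=\nu_r(k)(k-r)/\chi(r)$. Hence $\partial_r^2\nu_r=H\nu_r$, where $H$ is a quadratic polynomial with positive leading coefficient. Differentiating $\sum\nu_r(k)=1$ and $\sum k\nu_r(k)=r$ twice shows that $H$ is orthogonal to affine functions in $L^2(\nu_r)$. In particular $H$ has two distinct real roots. Extend $g$ to a concave function on $\R$, and let $l$ be the affine function that agrees with it at these roots. Then $(g-l)H\le0$. This product does not vanish identically on $\N$, because $g$ is not affine on $\N$. Therefore $\Phi''(r)=\sum_k(g-l)(k)H(k)\nu_r(k)<0$.
\end{proof}

\subsection{Limit equation}\label{ssec:limit}
Let $S^\infty_t\rho$ be the entropy solution of \eqref{eq:CL} with initial datum $\rho$, in the sense of Kruzhkov \cite[Chapter 6]{Daf}. We use the following case of Rezakhanlou's theorem.

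\begin{thm}[\cite{Rez91}]\label{thm:hydro}
Let $p$ and $g$ satisfy our standing assumptions, and let the process start from a continuous profile $\rho$. For every $t\ge0$ and $\varphi\in C_c^\infty(\R^d)$,
\[
N^{-d}\sum_x\varphi(x/N)\eta_x(t)\longrightarrow\int\varphi\,S^\infty_t\rho\qquad\text{in probability.}
\]
\end{thm}

In the rest of this subsection $g$ is concave. Equation \eqref{eq:CL} is a family of one-dimensional conservation laws on the lines parallel to $\gamma$. The function obtained by solving it on each line satisfies Kruzhkov's inequalities by Fubini's theorem, so it is the entropy solution. Set
\[
c_-:=\Phi'(\bar\rho),\qquad c_+:=\Phi'(0)=g(1),\qquad \Psi(c):=\max_{0\le r\le\bar\rho}\big(\Phi(r)-cr\big).
\]
On $[c_-,c_+]$ the function $\Psi$ is $C^1$ and strictly convex, with $\Psi'=-(\Phi')^{-1}$. For $t>0$, $y\in\R^d$ and $\theta\in\R$, define
\begin{equation}\label{eq:lax}
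J_t(y+\theta\gamma):=\min_{\theta-tc_+\le\alpha\le\theta-tc_-}\Big\{\int_\alpha^\theta\rho(y+\sigma\gamma)\,d\sigma+t\,\Psi\Big(\frac{\theta-\alpha}{t}\Big)\Big\}.
\end{equation}
The right-hand side depends on $(y,\theta)$ only through $y+\theta\gamma$. Lax's formula (\cite{Lax}, \cite[Chapter 11]{Daf}) states that, in the sense of distributions,
\begin{equation}\label{eq:lax2}
S^\infty_t\rho=\rho-\gamma\cdot\nabla J_t .
\end{equation}
Let $\cM(t,\theta;y)$ be the compact set of minimisers in \eqref{eq:lax}. It satisfies $\cM(t,\theta;y+b\gamma)=\cM(t,\theta+b;y)-b$. The following properties are classical.

\begin{lemma}\label{lem:min}
Let $\alpha\in\cM(t,\theta;y)$.
\begin{enumerate}[(i)]
\item If $\theta'>\theta$ and $\alpha'\in\cM(t,\theta';y)$, then $\alpha'\ge\alpha$.
\item If $\rho_n(y_n+\,\cdot\,\gamma)\to\rho(y+\,\cdot\,\gamma)$ almost everywhere on $\R$, then every limit point of minimisers for $(\rho_n,t,\theta,y_n)$ belongs to $\cM(t,\theta;y)$.
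\item If $0<s<t$ and $\beta=\alpha+\frac st(\theta-\alpha)$, then $\alpha\in\cM(s,\beta;y)$.
\item If $\rho$ is continuous, then $\theta=\alpha+t\,\Phi'(\rho(y+\alpha\gamma))$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $\alpha'<\alpha$, then $\alpha'$ is allowed for $\theta$ and $\alpha$ is allowed for $\theta'$. Exchanging them lowers the sum of the two costs, by strict convexity of $\Psi$.

(ii) The functions being minimised converge uniformly.

(iii) Any $\alpha'$ allowed for $(s,\beta)$ is allowed for $(t,\theta)$. By convexity,
$t\Psi(\frac{\theta-\alpha'}t)\le s\Psi(\frac{\beta-\alpha'}s)+(t-s)\Psi(\frac{\theta-\beta}{t-s})$, with equality for $\alpha'=\alpha$.

(iv) In the variable $c=(\theta-\alpha)/t$, the cost has derivative $t[\rho(y+\alpha\gamma)-(\Phi')^{-1}(c)]$. This is nonpositive at $c_-$ and nonnegative at $c_+$. It therefore vanishes at every minimiser, including at an endpoint.
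\end{proof}

\begin{definition}\label{def:flow}
For $0\le s<t$, the positions at time $s$ of the backward characteristics from $(t,\theta)$ form the set
\[
\cB_{s,t}(\theta;y):=\big\{(1-\tfrac st)\alpha+\tfrac st\theta\;;\;\alpha\in\cM(t,\theta;y)\big\}.
\]
We define
\[
\kappa_{s,t}(y):=\sup\{\theta;\ \cB_{s,t}(\theta;y)\subset(-\infty,0)\},\qquad
\kappa^+_{s,t}(y):=\inf\{\theta;\ \cB_{s,t}(\theta;y)\subset(0,\infty)\},
\]
together with $\kappa_{t,t}:=0$, $X_{s,t}(y):=y+\kappa_{s,t}(y)\gamma$ and $X_t:=X_{0,t}$. The line $y+\R\gamma$ is \emph{good} if almost all of its points are continuity points of $\rho$. The point $y$ is \emph{regular} for $(s,t)$ if its line is good and $\kappa_{s,t}(y)=\kappa^+_{s,t}(y)$.
\end{definition}

By Lemma~\ref{lem:min}(i), we have $(t-s)c_-\le\kappa_{s,t}\le\kappa^+_{s,t}\le(t-s)c_+$ and
\begin{equation}\label{eq:sides}
\cB_{s,t}(\theta;y)\subset
\begin{cases}
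(-\infty,0)&\text{if }\theta<\kappa_{s,t}(y),\\
\{0\}&\text{if }\kappa_{s,t}(y)<\theta<\kappa^+_{s,t}(y),\\
(0,\infty)&\text{if }\theta>\kappa^+_{s,t}(y).
\end{cases}
\end{equation}

\begin{lemma}\label{lem:flow}
Let $0\le s<t$.
\begin{enumerate}[(i)]
\item If $s>0$, then $\kappa_{s,t}=\kappa^+_{s,t}$, and $b+\kappa_{s,t}(y+b\gamma)\le\kappa_{s,t}(y)+bt/s$ for all $y$ and all $b\ge0$.
\item Almost every point is regular, and $X_{s,t}$ is continuous at every regular point.
\item If $\rho$ is continuous, every point is regular. In this case $\alpha\in\cM(t,\theta;y)$ implies $\kappa_{0,\tau}(y+\alpha\gamma)=\tau(\theta-\alpha)/t$ for $0\le\tau\le t$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\theta<\theta'$, $\beta\in\cB_{s,t}(\theta;y)$ and $\beta'\in\cB_{s,t}(\theta';y)$. Lemma~\ref{lem:min}(i) gives $\beta'-\beta\ge\frac st(\theta'-\theta)$. This excludes the middle case of \eqref{eq:sides}. If moreover $\kappa_{s,t}(y)<\theta<\theta'<b+\kappa_{s,t}(y+b\gamma)$, then $\beta>0$ and $\beta'<b$, so that $\theta'-\theta\le bt/s$.

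(ii) Almost every line is good, by Fubini's theorem. At points of good lines, $\kappa_{s,t}$ is lower semicontinuous and $\kappa^+_{s,t}$ is upper semicontinuous, by \eqref{eq:sides} and Lemma~\ref{lem:min}(ii). This gives measurability, and continuity at regular points. On the open interval with endpoints $b+\kappa_{s,t}(y+b\gamma)$ and $b+\kappa^+_{s,t}(y+b\gamma)$ we have $\cB_{s,t}(\cdot\,;y)=\{b\}$. These intervals are thus disjoint for distinct $b$. So a good line contains at most countably many points that are not regular.

(iii) For $s=0$, Lemma~\ref{lem:min}(iv) excludes the middle case of \eqref{eq:sides}. The last assertion then follows from Lemma~\ref{lem:min}(iii) and \eqref{eq:sides}.
\end{proof}

\subsection{The second class particle}\label{ssec:second}
Add one particle at site $x$ at time $s$, and use the same Poisson processes. At time $t\ge s$ the two configurations differ by one particle, whose position we call $X^N_{s,t}(x)$. Given the whole trajectory $\eta(\cdot)$, this \emph{second class particle} is a Markov chain that jumps from $x$ to $x+z$ at rate $Np(z)a(\eta_x(t))$. We write $n^N_{s,t}(x)$ for the number of its jumps during $[s,t]$.

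Only the holding times depend on $\eta$, and this allows the following construction. Let $(\xi_k)_{k\ge0}$ be a random walk with steps of law $p$, and set $\bar a:=\sup a$. Give each \emph{index} $k\ge0$ a Poisson clock of points $(t,v)\in\R_+\times(0,\bar a]$ with intensity $N\,dt\,dv$. The walk, these clocks and $\eta(\cdot)$ are independent. A \emph{marker} moves from index $k$ to $k+1$ at those points of the $k$-th clock for which $v\le a(\eta_{\xi_k}(t))$.

Let $e_k$ be the index at time $t$ of the marker that is at $k$ at time $s$. Given $\eta(\cdot)$ and $\xi_0,\dots,\xi_k$, the pair $(\xi_{e_k},e_k-k)$ has the conditional law of $(X^N_{s,t}(\xi_k),n^N_{s,t}(\xi_k))$. We shall use three immediate properties.

\begin{enumerate}[(P1)]
\item Markers on the same path never overtake each other.
\item If $g$ is concave and $\eta(\cdot)\le\eta'(\cdot)$, a marker driven by $\eta'$ never overtakes one driven by $\eta$.
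\item Given $\eta(\cdot)$, the number of jumps is stochastically bounded by a Poisson variable of mean $N\bar a(t-s)$. Hence, by the law of large numbers for $\xi$,
\[
X^N_{s,t}(x)=x+n^N_{s,t}(x)\,\gamma+o(N)\qquad\text{in probability, uniformly in }x.
\]
\end{enumerate}
By the Poisson bound, for each compact set $K$ and each $t$ there is a ball $B$ such that
\begin{equation}\label{eq:tail}
\sum_{x\notin NB}\PP\big(X^N_{s,t}(x)\in NK\,\big|\,\eta(\cdot)\big)\le Ce^{-cN},\qquad0\le s\le t .
\end{equation}

\section{Semigroup differentials and fluctuations}\label{sec:abs}

The method of \cite{Car,MM,MMW} compares the particle semigroup $T^N_tF(\eta)=\E[F(\eta(t))\,|\,\eta(0)=\eta]$ with the pullback of observables by $S^\infty_t$. In this section we compare the differentials of the two semigroups, and we relate these differentials to fluctuations.

\subsection{Abstract framework}
Let $\cP$ be the set of compactly supported profiles with values in $[0,\bar\rho]$. A process started from $\rho\in\cP$ has finitely many particles. For $f:\Z^d\to\R$ we write $\ps\eta f=\sum_x\eta_xf(x)$, we let $\|f\|_q$ be the norm of $\ell^q(\Z^d)$, and we set
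\[
Af(x):=\sum_zp(z)\big(f(x+z)-f(x)\big),\qquad\Gamma f(x):=\sum_zp(z)\big(f(x+z)-f(x)\big)^2 .
\]
The differential of a function $F$ of finite configurations is $D_xF(\eta):=F(\eta+\delta_x)-F(\eta)$. For Lipschitz $f$ we define
\[
U^f_t:=T^N_t\ps{\cdot}{f},\qquad u^f_t(x,\eta):=D_xU^f_t(\eta).
\]
The operators $A$ and $\Gamma$, and the norms, act on the variable $x$ of $u^f_t$.

For $\varphi:\R^d\to\R$ let $\varphi^N(x):=\varphi(x/N)$. Our space of test functions is
\[
\cF:=\{y\mapsto\varphi(y)+b\,\gamma\cdot y\;;\;\varphi\in C_c^\infty(\R^d),\ b\in\R\}.
\]
Let $\cF_+$ be the cone of those $\varphi\in\cF$ for which $A\varphi^N\ge0$ for all $N$. We have $|A\varphi^N|\le R\|\nabla\varphi\|_\infty/N$, while $A$ maps $x\mapsto\gamma\cdot x/N$ to the positive constant $|\gamma|^2/N$. Therefore
\begin{equation}\label{eq:cone}
\cF=\cF_+-\cF_+ .
\end{equation}

\subsection{Abstract theorem}

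\begin{assump}[Particle system]
There is a constant $C_1$ such that, for every $\rho\in\cP$ and every $N$:
\begin{enumerate}[(i)]
\item $\Var F(\eta(0))\le C_1\sum_x\E|D_xF(\eta(0))|^2$ for all square integrable $F$;
\item $\E[g(\eta_x(t))F(\eta(t)-\delta_x)]\le C_1\,\E F(\eta(t))$ for all $F\ge0$, $x\in\Z^d$ and $t\ge0$.
\end{enumerate}
\end{assump}

\begin{assump}[Differentiability of the limit semigroup]
If $\rho\in\cP$ is continuous with $\sup\rho<\bar\rho$, if $\psi\in C_c(\{\rho>0\})$ and if $\varphi\in\cF$, then
\[
\lim_{\delta\to0}\frac1\delta\int\varphi\,\big(S^\infty_t(\rho+\delta\psi)-S^\infty_t\rho\big)=\int\psi\,(\varphi\circ X_t),
\]
where $X_t$ is the flow associated with $\rho$.
\end{assump}

\begin{assump}[Consistency]
If the process starts from a continuous $\rho\in\cP$ and $\varphi\in\cF$, then $N^{-d}\,\E\,U_t^{\varphi^N}(\eta(0))\to\int\varphi\,S^\infty_t\rho$.
\end{assump}

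\begin{assump}[Differential stability]
There is a constant $C_4$ such that the following holds for all $N$, $t$, $\eta$ and all Lipschitz $f$, with $u=u^f_t(\cdot,\eta)$.
\begin{enumerate}[(i)]
\item We have $\|u-f\|_\infty\le C_4Nt\|Af\|_\infty$. If $f$ has finite support, then also
\[
\|u\|_\infty\le\|f\|_\infty,\qquad\|Au\|_1\le\|Af\|_1,\qquad\|u\|_1\le\|f\|_1+C_4Nt\|Af\|_1 .
\]
\item If $Af\ge0$, then $Au\ge0$ and $D_xD_yU^f_t\le0$ for all $x,y\in\Z^d$.
\end{enumerate}
\end{assump}

\begin{thm}[Abstract theorem]\label{thm:abs}
Let the process start from $\rho\in\cP$, and let $t\ge0$.
\begin{enumerate}[(1)]
\item Assume {\bf(A1)} and {\bf(A4i)}. For finitely supported $f$ and $h$,
\begin{multline}\label{eq:main}
\Var\big(\ps{\eta(t)}f-\ps{\eta(0)}h\big)\\
\le C_1\sum_x\E\big|u^f_t(x,\eta(0))-h(x)\big|^2+C_1N\int_0^t\sum_x\E\,\Gamma u^f_{t-s}(x,\eta(s))\,ds .
\end{multline}
Moreover $\sum_x\Gamma u^f_\tau(x,\eta)\le2\|f\|_\infty\|Af\|_1$ for all $\tau$ and $\eta$, and
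\begin{equation}\label{eq:var}
\Var\ps{\eta(t)}f\le C_1\|f\|_\infty\big(\|f\|_1+(C_4+2)Nt\|Af\|_1\big).
\end{equation}
\item Assume {\bf(A2)}, {\bf(A3)} and {\bf(A4)}. For $\rho$, $\psi$ and $\varphi$ as in {\bf(A2)},
\begin{equation}\label{eq:C1}
I_N:=N^{-d}\sum_x\psi(x/N)\,\E\,u_t^{\varphi^N}(x,\eta(0))\longrightarrow\int\psi\,(\varphi\circ X_t).
\end{equation}
\end{enumerate}
\end{thm}

\begin{proof}
\emph{Step 1: proof of (1).} Write
\[
\ps{\eta(t)}f-\ps{\eta(0)}h=\big[U^f_t(\eta(0))-\ps{\eta(0)}h\big]+\big[\ps{\eta(t)}f-U^f_t(\eta(0))\big].
\]
The two terms are uncorrelated. By {\bf(A1i)}, the variance of the first is bounded by the first sum in \eqref{eq:main}. The second is the increment over $[0,t]$ of the martingale $U^f_{t-s}(\eta(s))$. Given the number of particles, this martingale and the jump rates are bounded. Its variance is therefore
\[
N\int_0^t\sum_x\E\big[g(\eta_x(s))\,\Gamma u^f_{t-s}(x,\eta(s)-\delta_x)\big]\,ds ,
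\]
and {\bf(A1ii)} gives \eqref{eq:main}. For $u\in\ell^1$ we have $\sum_x\Gamma u=-2\sum_xu\,Au\le2\|u\|_\infty\|Au\|_1$ and $\|u\|_2^2\le\|u\|_\infty\|u\|_1$. The remaining assertions follow from {\bf(A4i)}, taking $h=0$.

\medskip\noindent
\emph{Step 2: two Taylor inequalities.} To prove (2) we may assume, by linearity and \eqref{eq:cone}, that $\psi\ge0$ and $\varphi\in\cF_+$. Take $\delta>0$ so small that $\rho\pm\delta\psi\in\cP$. Couple initial configurations $\eta^-\le\eta\le\eta^+$ with profiles $\rho-\delta\psi$, $\rho$ and $\rho+\delta\psi$, independently at different sites. Set $U=U_t^{\varphi^N}$ and $u=u_t^{\varphi^N}(\cdot,\eta)$. By {\bf(A4ii)}, each $D_xU$ is a nonincreasing function of the configuration. Adding particles one at a time, we get
\begin{equation}\label{eq:taylor}
U(\eta^+)-U(\eta)\le\ps{\eta^+-\eta}u,\qquad U(\eta)-U(\eta^-)\ge\ps{\eta-\eta^-}u .
\end{equation}

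\medskip\noindent
\emph{Step 3: replacing the increments by their means.} Let $\zeta$ be either $\eta^+-\eta-\delta\psi^N$ or $\eta-\eta^--\delta\psi^N$. The $\zeta_x$ are independent and centred, and their variances are bounded. They vanish outside $NK$, where $K$ is a cube containing $\supp\psi$. They are not independent of $u$, but we claim that
\begin{equation}\label{eq:bias}
\E|\ps\zeta u|\le CN^{d-1/4}.
\end{equation}
Let $k=\lfloor\sqrt N\rfloor$ and $Q=k^{-1}\sum_{j<k}(I+A)^j$. Then $Qu(x)=\sum_zq(z)u(x+z)$ for a probability $q$ supported in $\{|z|\le kR\}$. The walk $\xi$ is transient since $\gamma\ne0$, so $\max q\le C/k$.

By {\bf(A4i)}, $|u|\le C$ within distance $kR$ of $NK$. By {\bf(A4ii)}, $Qu\ge u$. In the sum of $Qu-u$ over $NK$, only a boundary layer of width $kR$ does not cancel. Hence
\[
\sum_{x\in NK}(Qu-u)^2(x)\le C\sum_{x\in NK}(Qu-u)(x)\le CkN^{d-1},
\]
and the Cauchy--Schwarz inequality gives $\E|\ps\zeta{u-Qu}|\le CN^d(k/N)^{1/2}$. Next, by independence, $\E|Q^*\zeta(x)|^2\le C\sum_zq(z)^2\le C/k$. Therefore $\E|\ps\zeta{Qu}|=\E|\ps{Q^*\zeta}u|\le CN^dk^{-1/2}$. This proves \eqref{eq:bias}.

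\medskip\noindent
\emph{Step 4: conclusion.} Take expectations in \eqref{eq:taylor}, and use \eqref{eq:bias} and {\bf(A3)}. We obtain
\begin{align*}
\liminf_NI_N&\ge\frac1\delta\int\varphi\,\big(S^\infty_t(\rho+\delta\psi)-S^\infty_t\rho\big),\\
\limsup_NI_N&\le\frac1\delta\int\varphi\,\big(S^\infty_t\rho-S^\infty_t(\rho-\delta\psi)\big).
\end{align*}
Letting $\delta\to0$ and using {\bf(A2)} gives \eqref{eq:C1}.
\end{proof}

\section{Application to the zero-range process}\label{sec:app}

This section proves the following two theorems. In both, the process starts from $\rho_0$.

\begin{thm}\label{thm:var}
There is a constant $C$, depending only on $g$ and $\sup\rho_0$, such that for all $N$, all $t\ge0$ and all finitely supported $f$,
\[
\Var\ps{\eta(t)}f\le C\|f\|_\infty\big(\|f\|_1+Nt\|Af\|_1\big).
\]
In particular $\E|Y^N_t(\varphi)|^2\le C_\varphi(1+t)$ for $\varphi\in C_c^\infty(\R^d)$.
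\end{thm}

\begin{thm}\label{thm:second}
Let $g$ be concave, let $0\le s<t$, and let $y$ be regular for $(s,t)$. For every sequence $x_N\in\Z^d$ with $x_N/N\to y$, we have, in probability,
\[
N^{-1}n^N_{s,t}(x_N)\to\kappa_{s,t}(y),\qquad N^{-1}X^N_{s,t}(x_N)\to X_{s,t}(y).
\]
\end{thm}

\begin{rem}\label{rem:compact}
It suffices to prove these theorems, and Theorem~\ref{thm:clt} below, for $\rho_0\in\cP$. To see this, compare the processes started from $\rho_0$ and from $\rho_0\mathbf 1_{\{|y|\le L\}}$. Use the same Poisson processes, and the same initial occupations in $\{|x|\le LN\}$. A discrepancy can only spread along a chain of Poisson points with increasing times. Each link has length at most $R$, and each site is involved at rate at most $2N\|g\|_\infty$. So a chain of $m$ links reaches a given site before time $t$ with probability at most $(CNt)^m/m!$.

Fix a compact set $K$. For large $L$, the two processes then agree on $NK$ up to time $t$, outside an event of probability at most $Ce^{-cLN}$. Since fourth moments are bounded, the resulting error in $\ps{\eta(t)}f$ is exponentially small in $L^2$ when $f$ is bounded and supported in $NK$. For Theorem~\ref{thm:var} we let $L\to\infty$. For the other two theorems we fix a large $L$, and we use (P3) and the fact that $\kappa_{s,t}(y)$ and $\kappa^+_{s,t}(y)$ only depend on $\rho_0$ within distance $tc_+|\gamma|$ of $y$.

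From now on we assume that $\rho_0\in\cP$.
\end{rem}

We check {\bf(A1)}, {\bf(A3)} and {\bf(A4i)} in general, and {\bf(A2)} and {\bf(A4ii)} for concave $g$. Theorem~\ref{thm:var} then follows from \eqref{eq:var}, since $\|\varphi^N\|_1+N\|A\varphi^N\|_1\le C_\varphi N^d$.

\subsection{Proof of assumption (A1)}
Set $\bar\lambda=\Phi(\bar\rho)<\|g\|_\infty$. Since $\nu_r(k)/\nu_r(k-1)=\Phi(r)/g(k)$, there are $q<1$ and $C$ such that $\nu_r(k)\le Cq^{k-j}\nu_r(j)$ for all $k\ge j$ and $r\le\bar\rho$. For $F:\N\to\R$, the Cauchy--Schwarz inequality gives
\[
|F(k)-F(0)|^2\le C\sum_{j<k}q^{-(k-j)/2}|F(j+1)-F(j)|^2 .
\]
Summing against $\nu_r(k)$ yields $\Var_{\nu_r}F\le C\sum_j\nu_r(j)|F(j+1)-F(j)|^2$. Tensorisation of the variance gives {\bf(A1i)}.

For {\bf(A1ii)}, let $\mu_t$ be the law of $\eta(t)$, and set $\pi(\eta)=\prod_x1/g(\eta_x)!$ on finite configurations. Then
\begin{equation}\label{eq:pi}
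g(\eta_x+1)\,\pi(\eta+\delta_x)=\pi(\eta).
\end{equation}
Let $\eta^*$ be the zero-range process with jump law $p(-\,\cdot)$. By \eqref{eq:pi}, the jump rates of $\eta$ and $\eta^*$ are adjoint with respect to $\pi$. Their total jump rates coincide, so their transition kernels are adjoint as well. We have $\mu_0=F_0\pi$, where $F_0(\eta)$ is a constant times $\prod_x\Phi(\rho(x/N))^{\eta_x}$. Hence
\[
\mu_t(\eta)=\pi(\eta)\,\E\big[F_0(\eta^*(t))\,\big|\,\eta^*(0)=\eta\big].
\]
Adding a particle to $\eta^*(0)$ adds exactly one particle to $\eta^*(t)$, and $F_0(\eta+\delta_y)\le\bar\lambda F_0(\eta)$ for every $y$. Together with \eqref{eq:pi}, this gives
\[
g(\eta_x+1)\,\mu_t(\eta+\delta_x)\le\bar\lambda\,\mu_t(\eta).
\]
Multiplying by $F(\eta)$ and summing over $\eta$ proves {\bf(A1ii)}.

\subsection{Proof of assumption (A2)}
In dimension one, differentiability of this kind is classical; see for example \cite{BJ}. We derive it from Lax's formula. Let $t>0$, and let $J^\delta_t$ be the function \eqref{eq:lax} for $\rho+\delta\psi$. By \eqref{eq:lax2}, the quotient in {\bf(A2)} equals
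\[
\int\psi\varphi+\int\frac{J^\delta_t-J_t}{\delta}\,\gamma\cdot\nabla\varphi .
\]
The functions $(J^\delta_t-J_t)/\delta$ are bounded by $tc_+\|\psi\|_\infty$ and vanish outside a fixed compact set.

By Lemma~\ref{lem:min}(i), the set $\cM(t,0;x)$ is a single point $-\ell(x)$, except for countably many $x$ on each line. At such an $x$, test each of the two minimisation problems with a minimiser of the other. With Lemma~\ref{lem:min}(ii), this gives
\[
\frac{J^\delta_t(x)-J_t(x)}\delta\longrightarrow\int_0^{\ell(x)}\psi(x-\theta\gamma)\,d\theta .
\]
We apply dominated convergence and substitute $x=y+\theta\gamma$. The condition $\theta<\ell(y+\theta\gamma)$ says that the element of $\cM(t,\theta;y)$ is negative. By \eqref{eq:sides} and Lemma~\ref{lem:flow}(iii), it holds for $\theta<\kappa_{0,t}(y)$ and fails for $\theta>\kappa_{0,t}(y)$. The limit of the quotient is therefore
\[
\int\psi(y)\Big[\varphi(y)+\int_0^{\kappa_{0,t}(y)}\gamma\cdot\nabla\varphi(y+\theta\gamma)\,d\theta\Big]dy=\int\psi\,(\varphi\circ X_t).
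\]

\subsection{Proof of assumption (A3)}
The total number of particles, divided by $N^d$, is bounded in $L^2$. For $\varphi\in C_c^\infty$ the claim thus follows from Theorem~\ref{thm:hydro}. Since $S^\infty_t\rho$ has compact support, it remains to show that $N^{-d}\,\E U_t^{\varphi^N}(\eta(0))\to0$ when $\varphi$ is Lipschitz and vanishes on a large ball.

By the definition of the second class particle,
\begin{equation}\label{eq:rep}
u^f_t(x,\eta)=\E\big[f(X^N_{0,t}(x))\,\big|\,\eta(0)=\eta\big].
\end{equation}
For $f=\varphi^N$, property (P3) shows that this tends to $0$, uniformly in $\eta$ and in $x\in N\supp\rho$. Building $\eta(0)$ one particle at a time expresses $U^f_t(\eta(0))$ as a sum with one such term per particle. This proves {\bf(A3)}.

\subsection{Proof of assumption (A4)}
Fix $t$ and a Lipschitz function $f$. For $0\le s\le t$ define the random function
\begin{equation}\label{eq:w}
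w_s(x):=\E\big[f(X^N_{s,t}(x))\,\big|\,\eta(\cdot)\big].
\end{equation}
By \eqref{eq:rep} and the Markov property,
\begin{equation}\label{eq:uw}
u^f_{t-s}(x,\eta(s))=\E[w_s(x)\,|\,\eta(s)] .
\end{equation}
Thus {\bf(A4)} follows, with $C_4=\bar a$, from the next lemma. For the second differential, apply its last part to the trajectories issued from $\eta$ and $\eta+\delta_y$.

\begin{lemma}\label{lem:w}
The following statements hold for every trajectory $\eta(\cdot)$.
\begin{enumerate}[(i)]
\item The function $w_0$ satisfies the four inequalities of {\bf(A4i)}, with $C_4=\bar a$.
\item If $Af\ge0$, then $Aw_s\ge0$.
\item If $Af\ge0$, $g$ is concave and $\eta(\cdot)\le\eta'(\cdot)$, then $w'_s\le w_s$, where $w'$ is defined from $\eta'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The two bounds in $\ell^\infty$ follow from \eqref{eq:w} and Dynkin's formula. Let $f$ have finite support. Set $a_s(x)=a(\eta_x(s))$, which is piecewise constant in $s$. The backward Kolmogorov equation $-\partial_sw_s=Na_s\,Aw_s$ holds in $\ell^1$. Applying $A$ to it shows that $m_s=Aw_s$ solves
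\[
-\partial_sm_s=NA(a_sm_s),\qquad m_t=Af .
\]
The bounded operator $m\mapsto A(a_sm)$ has nonnegative off-diagonal entries, and $\sum_xA(a_sm)(x)=0$. It therefore generates contractions of $\ell^1$, and $\|Aw_s\|_1\le\|Af\|_1$. Integrating the equation for $w_s$ gives the bound on $\|w_0\|_1$.

(ii) Use the construction of Section~\ref{ssec:second} with $\xi_0=x$, and condition on the trajectory and on the clocks of the markers. Then $f(\xi_k)$ is a submartingale. The final indices $e_0$ and $e_1$ are stopping times of $\xi$. They are bounded by the index that a marker started at $1$ would reach if it accepted every point of the clocks. Since $e_0\le e_1$ by (P1), optional stopping gives
\[
w_s(x)=\E[f(\xi_{e_0})\,|\,\eta(\cdot)]\le\E[f(\xi_{e_1})\,|\,\eta(\cdot)]=\sum_zp(z)\,w_s(x+z).
\]

(iii) By (P2) we have $e'_0\le e_0$, and optional stopping applies in the same way.
\end{proof}

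\subsection{Proof of Theorem \ref{thm:second}}
By (P3) it suffices to consider the number of jumps. Below, ``with high probability'' means with probability tending to $1$ as $N\to\infty$.

\medskip\noindent
\emph{Step 1: continuous profiles and typical starting points.} Let the process start from a continuous $\rho\in\cP$ with $\sup\rho<\bar\rho$. Let $O=\{\rho>0\}$ and $\tau\ge0$. In this step, $X_\tau$ and $\kappa_{0,\tau}$ refer to $\rho$; they are continuous by Lemma~\ref{lem:flow}. By \eqref{eq:C1} and \eqref{eq:rep}, the measures
\[
N^{-d}\sum_x\delta_{x/N}\otimes\operatorname{Law}\big(X^N_{0,\tau}(x)/N\big)
\]
converge vaguely on $O\times\R^d$ to the image of Lebesgue measure under $y\mapsto(y,X_\tau(y))$. After multiplication by a nonnegative $\psi\in C_c(O)$, the total masses converge too, so the convergence is weak. We test it against $(y,z)\mapsto\min(1,|z-X_\tau(y)|)$ and use (P3). This gives, for every compact $K\subset O$ and every $\eps>0$,
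\begin{equation}\label{eq:avg}
N^{-d}\sum_{x\in NK}\PP\big(|N^{-1}n^N_{0,\tau}(x)-\kappa_{0,\tau}(x/N)|>\eps\big)\longrightarrow0 .
\end{equation}

\medskip\noindent
\emph{Step 2: comparison profiles.} For $j\ge1$, mollify at scale $1/j$ the infimum and the supremum of $\rho_0$ over open balls of radius $2/j$. Add a wide bump of height $1/j$ to the second function. We obtain continuous $\rho^\pm_j\in\cP$ with $\sup\rho_j^\pm<\bar\rho$, such that
\[
\rho^-_j(z+h)\le\rho_0(z)\le\rho^+_j(z+h)\qquad\text{for all }z\text{ and all }|h|\le1/j .
\]
Moreover $\rho^+_j>0$ on $\{|z|\le j\}$, and $\rho^\pm_j\to\rho_0$ at every continuity point of $\rho_0$. Write $\PP^\rho$ for the law of the process started from $\rho$. Translation invariance, preservation of order and (P2) give, whenever $|x'-x|\le N/j$ and for all $m$,
\begin{equation}\label{eq:compare}
\PP^{\rho^+_j}\big(n^N_{s,t}(x')>m\big)\le\PP^{\rho_0}\big(n^N_{s,t}(x)>m\big)\le\PP^{\rho^-_j}\big(n^N_{s,t}(x')>m\big).
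\end{equation}

\medskip\noindent
\emph{Step 3: upper bound.} Let $\theta>\kappa_{s,t}(y)$. Since $y$ is regular, $\cB_{s,t}(\theta;y)\subset(0,\infty)$. By Lemma~\ref{lem:min}(ii), the same inclusion holds for $\rho^-_j$ when $j$ is large. Fix such a $j$, and a minimiser $\alpha$ for $(\rho^-_j,t,\theta,y)$. Then
\[
\beta:=(1-\tfrac st)\alpha+\tfrac st\theta>0 .
\]
If $\rho^-_j(y+\alpha\gamma)=0$, then Lemma~\ref{lem:min}(iv) gives $\theta=\beta+(t-s)c_+$. Since $c_+=g(1)=\bar a$, property (P3) shows that $n^N_{s,t}(x_N)\le\theta N$ with high probability.

Suppose now that $\rho^-_j(y+\alpha\gamma)>0$, and let $\kappa^j$ refer to $\rho^-_j$. By Lemma~\ref{lem:flow}(iii),
\[
\kappa^j_{0,s}(y+\alpha\gamma)=\beta-\alpha,\qquad\kappa^j_{0,t}(y+\alpha\gamma)=\theta-\alpha .
\]
Let $0<\eps<\beta$ and $L>|\alpha|$. Choose $0<r<1/(4j)$ so small that, on the closed ball $K$ with centre $y+\alpha\gamma$ and radius $2r$, the profile $\rho^-_j$ is positive and both $\kappa^j_{0,s}$ and $\kappa^j_{0,t}$ vary by less than $\eps/2$.

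Start the process from $\rho^-_j$. Take $\xi_0$ uniform among the lattice points within distance $Nr$ of $N(y-L\gamma)$. Place a first marker at index $k_1=\lfloor(L+\alpha)N\rfloor$ at time $0$. We have $\PP(\xi_{k_1}=x)\le CN^{-d}$ for all $x$, and $\xi_{k_1}\in NK$ with high probability. By \eqref{eq:avg}, with high probability the index of this marker exceeds $(L+\beta-\eps)N>LN$ at time $s$, and it is less than $(L+\theta+\eps)N-1$ at time $t$.

Place a second marker at index $k_2=\lfloor LN\rfloor$ at time $s$. With high probability it starts behind the first one. By (P1), it then makes at most $(\theta+\eps)N$ jumps during $[s,t]$. Its starting site $x'=\xi_{k_2}$ is independent of $\eta(\cdot)$, of the clocks and of the later steps of $\xi$. Moreover $|x'-x_N|\le N/j$ with high probability. Averaging the right inequality in \eqref{eq:compare} over $x'$ gives
\[
\PP^{\rho_0}\big(n^N_{s,t}(x_N)>(\theta+\eps)N\big)\longrightarrow0 .
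\]

\medskip\noindent
\emph{Step 4: lower bound.} Let $\theta<\kappa_{s,t}(y)$, and use $\rho^+_j$. For large $j$, every minimiser $\alpha$ satisfies $\beta<0$ and $\rho^+_j(y+\alpha\gamma)>0$. Repeat the construction of Step 3 with $0<\eps<|\beta|$. With high probability, the first marker is now behind the second at time $s$, and its index exceeds $(L+\theta-\eps)N$ at time $t$. So the second marker makes more than $(\theta-\eps)N$ jumps. The left inequality in \eqref{eq:compare} transfers this bound to $n^N_{s,t}(x_N)$.

In Steps 3 and 4, $\eps$ is arbitrarily small and $\theta$ is arbitrarily close to $\kappa_{s,t}(y)$. This proves the theorem. \qed

\section{Gaussian fluctuations}\label{sec:clt}

Theorem~\ref{thm:second} controls the first term on the right-hand side of \eqref{eq:main}. The second term involves differences between neighbouring sites, so convergence at typical points does not control it directly. We use subharmonicity instead, through a classical energy inequality for submartingales (compare \cite[Chapter VI]{DM}). In this section $g$ is concave.

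\begin{lemma}\label{lem:sub}
Let $(Z_k)_{0\le k\le n}$ be a square integrable submartingale for a filtration $(\cG_k)$, and let $Z^*=\max_k|Z_k|$. Then $\E\sum_{k<n}(Z_{k+1}-Z_k)^2\le9\,\E(Z^*)^2$.
\end{lemma}

\begin{proof}
Let $b_k=\E[Z_{k+1}-Z_k\,|\,\cG_k]\ge0$ and $V=\sum_{k<n}b_k$. Then
\[
\E V^2\le2\,\E\sum_kb_k\sum_{j\ge k}b_j=2\,\E\sum_kb_k(Z_n-Z_k)\le4\,\E[Z^*V],
\]
so that $\|V\|_{L^2}\le4\|Z^*\|_{L^2}$. The quantity to be bounded equals $\E Z_n^2-\E Z_0^2-2\,\E\sum_kZ_kb_k$. This is at most $\E(Z^*)^2+2\,\E[Z^*V]\le9\,\E(Z^*)^2$.
\end{proof}

\begin{lemma}\label{lem:noise}
Let $0<s<t$, let $\varphi\in\cF$, and let $w_s$ be given by \eqref{eq:w} with $f=\varphi^N$. For every ball $B$,
\[
\lim_{N\to\infty}N^{1-d}\sum_{x\in NB}\E\,\Gamma w_s(x)=0 .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:cone} and the inequality $\Gamma(w-w')\le2\Gamma w+2\Gamma w'$, we may assume that $\varphi\in\cF_+$. Set $\Lambda=\|\nabla\varphi\|_\infty$. Fix $\eps\in(0,1)$, and let $n=\lfloor\eps N\rfloor$.

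\medskip\noindent
\emph{Step 1: a submartingale along the path.} For $y\in\R^d$, use the construction of Section~\ref{ssec:second} with $\xi_0=\lfloor Ny\rfloor$. Let $\cG_k$ be generated by $\eta(\cdot)$ and $\xi_0,\dots,\xi_k$. Define
\[
Z_k:=w_s(\xi_k)-\varphi(X_{s,t}(y)),\qquad\Xi_N(y):=\max_{k\le n}\big|N^{-1}\xi_{e_k}-X_{s,t}(y)\big| .
\]
Here the time $s$ is frozen, and $k$ is the time parameter of $Z$. By Lemma~\ref{lem:w}(ii), $Z$ is a submartingale. Its increments satisfy $\E(Z_{k+1}-Z_k)^2=\E\,\Gamma w_s(\xi_k)$. Since $w_s(\xi_k)=\E[\varphi(\xi_{e_k}/N)\,|\,\cG_k]$, we have $|Z_k|\le\Lambda\,\E[\Xi_N(y)\,|\,\cG_k]$ for $k\le n$. Lemma~\ref{lem:sub} and Doob's maximal inequality give
\begin{equation}\label{eq:path}
\sum_{k<n}\E\,\Gamma w_s(\xi_k)\le36\,\Lambda^2\,\E\,\Xi_N(y)^2 .
\end{equation}

\medskip\noindent
\emph{Step 2: two markers control all the others.} By (P1), $e_0\le e_k\le e_n$ for $k\le n$. In particular $\Xi_N(y)\le C+Re_n/N$. By (P3), this is bounded in $L^4$, uniformly in $y$ and $N$.

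Suppose that the line of $y$ is good. By Lemma~\ref{lem:flow}(i), both $y$ and $y+\eps\gamma$ are regular for $(s,t)$. The site $\xi_n$ is independent of $\eta(\cdot)$, of the clocks and of the later steps, and $\xi_n/N\to y+\eps\gamma$ in probability. Theorem~\ref{thm:second} holds for arbitrary convergent sequences of starting points, so it applies to $\xi_n$ as well as to $\xi_0$. Using Lemma~\ref{lem:flow}(i) again, we get, in probability,
\[
\frac{e_0}N\to\kappa_{s,t}(y),\qquad\frac{e_n}N\to\eps+\kappa_{s,t}(y+\eps\gamma)\le\kappa_{s,t}(y)+\frac{\eps t}s .
\]
Also $\max_{j\le CN}|\xi_j-\xi_0-j\gamma|=o(N)$ in probability, for every $C$. Therefore
\begin{equation}\label{eq:osc}
\limsup_N\E\,\Xi_N(y)^2\le\big(|\gamma|\,\eps\,t/s\big)^2\qquad\text{for almost every }y .
\end{equation}

\medskip\noindent
\emph{Step 3: averaging over the starting point.} Let $B'$ be the ball concentric with $B$ whose radius is larger by $R+\sqrt d$. Counting measure is invariant for $\xi$, and $\xi$ moves by at most $RN$ in $n$ steps. Hence, for each $k<n$,
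\[
\int_{B'}\E\,\Gamma w_s(\xi_k)\,dy\ge N^{-d}\sum_{x\in NB}\E\,\Gamma w_s(x).
\]
Integrate \eqref{eq:path} over $B'$. Then use \eqref{eq:osc}, the uniform bound on $\E\,\Xi_N^2$ and Fatou's lemma. Since $n/N\to\eps$, we find
\[
\eps\,\limsup_NN^{1-d}\sum_{x\in NB}\E\,\Gamma w_s(x)\le36\,\Lambda^2|B'|\,\big(|\gamma|\,t/s\big)^2\,\eps^2 .
\]
Dividing by $\eps$ and letting $\eps\to0$ proves the lemma.
\end{proof}

\begin{thm}\label{thm:clt}
Let $d\ge1$, let $g$ be concave, and let the process start from an arbitrary profile $\rho_0$. For all $t\ge0$ and $\varphi\in C_c^\infty(\R^d)$,
\begin{equation}\label{eq:L2}
\E\big|Y^N_t(\varphi)-Y^N_0(\varphi\circ X_t)\big|^2\longrightarrow0 .
\end{equation}
For any $t_1,\dots,t_m\ge0$ and $\varphi_1,\dots,\varphi_m\in C_c^\infty(\R^d)$, the vector $(Y^N_{t_i}(\varphi_i))_{i\le m}$ converges in law to the centred Gaussian vector with covariance \eqref{eq:cov}. Its covariance matrix converges as well.
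\end{thm}

\begin{proof}
By Remark~\ref{rem:compact} we may assume that $\rho_0\in\cP$. The case $t=0$ of \eqref{eq:L2} is trivial, so let $t>0$. The function $\varphi\circ X_t$ is bounded and compactly supported. By Lemma~\ref{lem:flow}(ii), it is continuous almost everywhere.

Apply \eqref{eq:main} with $f=\varphi^N$ and $h=(\varphi\circ X_t)^N$. By \eqref{eq:rep}, \eqref{eq:uw} and Jensen's inequality, the left-hand side of \eqref{eq:L2} is at most $C_1(E_1+E_2)$, where
\begin{align*}
E_1&=\int_{\R^d}\E\Big|\varphi\big(N^{-1}X^N_{0,t}(\lfloor Ny\rfloor)\big)-\varphi\big(X_t(N^{-1}\lfloor Ny\rfloor)\big)\Big|^2dy,\\
E_2&=\int_0^tN^{1-d}\sum_x\E\,\Gamma u^f_{t-s}(x,\eta(s))\,ds .
\end{align*}
The integrand of $E_1$ is bounded. It tends to $0$ at every regular point, by Theorem~\ref{thm:second} and Lemma~\ref{lem:flow}(ii). The exterior of a large ball contributes a negligible amount, by \eqref{eq:tail}. Hence $E_1\to0$.

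The integrand of $E_2$ is at most $2N^{1-d}\|f\|_\infty\|Af\|_1\le C$, by Theorem~\ref{thm:abs}(1). By \eqref{eq:uw}, it is also at most $N^{1-d}\sum_x\E\,\Gamma w_s(x)$. This tends to $0$ for each $s\in(0,t)$, by Lemma~\ref{lem:noise} and \eqref{eq:tail}. Hence $E_2\to0$, and \eqref{eq:L2} follows.

Now let $b_1,\dots,b_m\in\R$, and set $\psi=\sum_ib_i\,\varphi_i\circ X_{t_i}$. By \eqref{eq:L2}, $\sum_ib_iY^N_{t_i}(\varphi_i)-Y^N_0(\psi)\to0$ in $L^2$. The variable $N^{d/2}Y^N_0(\psi)$ is a sum of $O(N^d)$ independent centred terms with bounded fourth moments. The variance of $Y^N_0(\psi)$ is a Riemann sum of the Riemann integrable function $\chi(\rho_0)\psi^2$. Lyapunov's central limit theorem and the Cram\'er--Wold device complete the proof.
\end{proof}

At a fixed time, $Y_t$ is thus a white noise. Its intensity $\sigma_t$ is the image of the measure $\chi(\rho_0(y))\,dy$ under $X_t$. We compute it in two cases.

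\begin{ex}[Before shocks]\label{ex:smooth}
Let $\rho_0$ be $C^1$ with bounded gradient, and suppose that $\inf\big(1+t\,\Phi''(\rho_0)\,\gamma\cdot\nabla\rho_0\big)>0$. Then $X_t(y)=y+t\,\Phi'(\rho_0(y))\gamma$ is a diffeomorphism. The density of $\sigma_t$ at $X_t(y)$ is
\[
\frac{\chi(\rho_0(y))}{1+t\,\Phi''(\rho_0(y))\,\gamma\cdot\nabla\rho_0(y)} .
\]
The product measure with profile $S^\infty_t\rho_0$ would give the numerator alone.
\end{ex}

\begin{ex}[Planar shocks and rarefactions]\label{ex:shock}
Let $\mathbf n$ be a unit vector with $\gamma\cdot\mathbf n>0$. Let $\rho_0=\rho_l$ on $\{y\cdot\mathbf n<0\}$, and $\rho_0=\rho_r$ elsewhere.

If $\rho_l<\rho_r$, there is a shock on the hyperplane $\Sigma_t=\{y\cdot\mathbf n=ct\,\gamma\cdot\mathbf n\}$, where $c=(\Phi(\rho_r)-\Phi(\rho_l))/(\rho_r-\rho_l)$. The map $X_t$ collapses a slab onto $\Sigma_t$ and translates the two remaining half-spaces. With $dS$ the surface measure on $\Sigma_t$, we get
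\[
\sigma_t=\chi(S^\infty_t\rho_0)\,dy+t\,(\gamma\cdot\mathbf n)\Big[\chi(\rho_l)\big(\Phi'(\rho_l)-c\big)+\chi(\rho_r)\big(c-\Phi'(\rho_r)\big)\Big]\,dS .
\]
The singular term is the multidimensional counterpart of the shock fluctuations of \cite{GP,FF}.

If $\rho_l>\rho_r$, then $\sigma_t$ gives no mass to the rarefaction fan. For test functions $\varphi$ supported in the fan, $Y^N_t(\varphi)\to0$ in $L^2$.
\end{ex}

\end{document}
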